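\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{THM}{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{DEF}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand\R{{\mathbb R}}
\newcommand\Rn{{\mathbb R^N}}
\renewcommand\H{{\mathcal H}}
\newcommand\En{{\mathcal E}}
\newcommand\e{\varepsilon}
\newcommand\Om{\Omega}
\newcommand\lam{\lambda}
\newcommand\bpsi{\boldsymbol\psi}
\newcommand\hP{\widehat P}
\newcommand\ub{\underline b}
\newcommand\ob{\overline b}
\newcommand\sd{\operatorname{sd}}
\newcommand\dist{\operatorname{dist}}
\newcommand\per{\operatorname{Per}}
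\newcommand\vol{\operatorname{Vol}}
\newcommand\dv{\operatorname{div}}
\newcommand\trace{\operatorname{trace}}

\begin{document}
\title{Finite-time faceting in volume-preserving crystalline mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the volume-preserving crystalline mean curvature flow turns general sets into exact polytopes in finite time. The result holds in every dimension, for every polytopal Wulff shape and every convex mobility. Unless it approaches configurations of touching Wulff shapes, any flat flow is, after a finite time, a disjoint union of convex polytopes with the facet normals of the Wulff shape. From then on it solves Taylor's system of ordinary differential equations and converges exponentially. The exception does not occur if the initial energy is below that of two equal Wulff shapes. The main step is an $\e$-regularity theorem, proved by comparing the contact sets of inscribed and circumscribed polytopes.
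\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Crystals with a non-smooth surface energy have flat facets in equilibrium. Since the work of Taylor \cite{Tay91} and of Angenent and Gurtin \cite{AG89}, their relaxation has been modeled by moving these facets in parallel. At fixed volume, the outer normal velocity of the evolving sets $\Om_t\subset\Rn$, $N\ge2$, obeys the law
\begin{align}
\label{model}\tag{M}
V=\psi(\nu)(-\kappa_\phi+\lam)\quad\hbox{ on }\partial\Om_t.
\end{align}
The curvature $\kappa_\phi$ is the formal first variation of $\per_\phi(\Om):=\int_{\partial^*\Om}\phi(\nu)\,d\H^{N-1}$, where $\nu$ is the outer normal, and the multiplier $\lam(t)$ keeps $|\Om_t|$ constant. The anisotropy $\phi$ and the mobility $\psi$ are the support functions of convex bodies $W$ and $W_\psi$ that contain the origin in their interiors. In this paper $\phi$ is \emph{purely crystalline}: the Wulff shape is a polytope
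$$
W=\{x: x\cdot p_i\le1\hbox{ for }1\le i\le I\},\quad\hbox{ with facets }\quad W_i=W\cap\{x\cdot p_i=1\}.
$$
No symmetry is assumed, $W$ need not be simple, and $\psi$ need not be related to $\phi$.

\medskip

Let us write $n:=N-1$, $\psi_i:=\psi(p_i)$, and $|\cdot|_n$ for the area of a subset of a hyperplane. For $h\in\R^I$ let
$$
P(h):=\{x:x\cdot p_i<h_i\hbox{ for all }i\},\qquad F_i(h):=\overline{P(h)}\cap\{x\cdot p_i=h_i\}.
$$
If all $F_i(h)$ have positive area, we set
$$
A_i(h):=\frac{|F_i(h)|_n}{|p_i|},\qquad \kappa_i(h):=\frac{d}{ds}\Big|_{s=0+}\log|F_i(h)+sW_i|_n .
$$
A disjoint union of polytopes $P(h^\alpha(t))$ whose facets stay intact moves by \emph{Taylor's system}
\begin{align}
\label{taylor}\tag{T}
\dot h^\alpha_i=\psi_i\big(\lam-\kappa_i(h^\alpha)\big),\qquad
\lam=\frac{\sum_{\alpha,i}\psi_iA_i(h^\alpha)\kappa_i(h^\alpha)}{\sum_{\alpha,i}\psi_iA_i(h^\alpha)}.
\end{align}

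For $N\ge3$ polyhedra do not describe the flow in general, since facets can break or bend \cite{BNP99}. Non-convex sets can also pinch off or collide. One therefore works with weak solutions, which are well understood when $\lam$ is prescribed \cite{GP18,CMP17,CMNP19}. For \eqref{model}, convex solutions exist globally and converge to a Wulff shape \cite{BCCN09}. I.~Kim, Kwon and Po\v{z}\'ar \cite{KKP22} constructed global solutions from non-convex sets with a reflection property. Their sets are Lipschitz and their multiplier is the derivative of a $C^{1/2}$ function. They left open the long-time behavior, as well as further regularity of $\lam$.

\medskip

Our goal is to show that weak solutions starting from general sets \emph{return to Taylor's system in finite time}. We work with flat flows, the limits of the minimizing movement scheme of \cite{ATW93,LS95} in the volume-preserving form of \cite{MSS16}; see Definition~\ref{def:flat}. The initial set $\Om_0$ is any nonempty bounded open set of finite perimeter with $|\partial\Om_0|=0$, and $m:=|\Om_0|$.

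\medskip

The closest earlier result is due to E.~Kim \cite{Kim26} and concerns $N=2$. For $\psi=\phi$ and under an angle condition on $W$, he shows that flat flows converge exponentially to a union of Wulff shapes, and that they eventually follow a system of ODEs if these shapes do not touch. His proof uses the regularity of planar almost minimizers, and he names the lack of such a theory as an obstacle for $N\ge3$. He also suggests that eventual regularity fails unless $\psi$ is compatible with $\phi$. For the isotropic flow with $N\le3$, convergence was studied in \cite{JN23,JMPS23,JMOS24} and eventual smoothness in \cite{AJJ26}; see \cite{KK24} for smooth planar anisotropies. Finite-time faceting is known for certain growing convex planar crystals \cite{GG13}. In higher dimensions there is a static result: Figalli and Zhang \cite{FZ22}, extending the planar theorem of \cite{FM11}, proved that equilibrium crystals of small mass are polytopes.

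\begin{THM}
\label{THM:1}
Let $(\Om_t)_{t\ge0}$ be any flat flow of \eqref{model} starting from $\Om_0$. There are an integer $\ell\ge1$ and $R>0$, with $\ell|RW|=m$ and $\ell\per_\phi(RW)\le\per_\phi(\Om_0)$, such that one of the following holds.
\begin{itemize}
\item[(a)] There is $T<\infty$ such that
$$
\Om_t=P(h^1(t))\cup\dots\cup P(h^\ell(t))\quad\hbox{ for all }t\ge T,
$$
where the polytopes have disjoint closures and $(h^\alpha)$ is a $C^{1,1}$ solution of \eqref{taylor}. They converge exponentially in the Hausdorff distance to pairwise disjoint translates of $RW$.
\item[(b)] $\ell\ge2$, and there are $t_j\to\infty$ and unions $G_j$ of $\ell$ translates of $RW$ such that $|\Om_{t_j}\Delta G_j|\to0$ and the least distance between two of these translates tends to zero.
\end{itemize}
In particular, {\rm(a)} holds with $\ell=1$ whenever
\begin{equation}
\label{eqn:two}
\per_\phi(\Om_0)<2^{1/N}N|W|^{1/N}m^{n/N}.
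\end{equation}
\end{THM}

The proof is completed in Section~\ref{sec:main}. Its core is the following $\e$-regularity theorem, where the faceting time is linear in the distance of the initial set from a polytope.

\begin{THM}
\label{THM:2}
There are $\e,C>0$, depending only on $\phi$ and $\psi$, with the following property. Suppose that $|\Om_0|=|W|$, $\per_\phi(\Om_0)\le\per_\phi(W)+\e$ and
$$
P(h_1-\gamma,\dots,h_I-\gamma)\subset\Om_0\subset P(h),\quad\hbox{ where }\max_i|h_i-1|\le\e\hbox{ and }0\le\gamma\le\e .
$$
Then every flat flow from $\Om_0$ satisfies Theorem~\ref{THM:1}{\rm(a)} with $\ell=1$ and $T=C\gamma$. In particular, if $\Om_0=P(h)$, the flat flow is unique and is given by \eqref{taylor}.
\end{THM}

For the initial data of \cite{KKP22}, recalled in Section~\ref{sec:main}, no energy bound is needed.

\begin{cor}
\label{cor:ref}
If $\phi$, $\psi$ and $\Om_0$ satisfy the reflection and volume conditions of \cite{KKP22}, then there is a flat flow from $\Om_0$ that satisfies Theorem~\ref{THM:1}{\rm(a)} with $\ell=1$.
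\end{cor}

\begin{remark}$\,$
\begin{itemize}
\item[1.] In case (a) the multiplier is Lipschitz on $[T,\infty)$. The time-discrete solutions become exact polytopes as well, so the convergence of energies assumed in \cite{LS95,MSS16} holds after time $T$.
\item[2.] We do not analyze case (b). Touching limits are also excluded from the eventual regularity results of \cite{Kim26,AJJ26}.
\item[3.] We do not claim that the flow in Corollary~\ref{cor:ref} coincides with the solutions constructed in \cite{KKP22}.
\end{itemize}
\end{remark}

\begin{ex}
Let $W=[-1,1]^N$ and $\Om_0=(0,1)^N\cup(s-1,s)^N$ with $0<s<1$. This is an $N$-dimensional version of \cite[Figure~1]{KKP22}. Since
$$
\per_\phi(\Om_0)=4N(1-s^n/2)<4N(1-s^N/2)^{n/N},
$$
condition \eqref{eqn:two} holds. Hence, for any mobility and however thin the neck is, every flat flow becomes a rectangular box in finite time and converges to a cube.
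\end{ex}

Let us explain the mechanism. We trap the evolving set between two polytopes close to $W$. A facet of either polytope moves with velocity about $\psi_i(\lam-n)$. If it touches the set on at most three quarters of its area, however, the Wulff inequality \emph{within the facet} lets it move towards the other polytope at a definite extra speed. Two distinct parallel facets cannot both have large contact sets, since this would cost too much perimeter. Thus the gap closes at a speed that does not degenerate with its width.

Since $\lam$ is not known to be bounded, we have to round the edges of the inner polytope by adding a multiple of $W_\psi$. We take this use of $W_\psi$ to absorb a rough forcing from \cite{KKP22}. Once the gap is closed, the volume constraint forces the rounding to disappear. The only regularity of minimizers that we use is the density estimate.

\medskip

\textbf{Outline of the paper.}
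Section~\ref{sec:geo} contains the inequalities for the facets of polytopes near $W$. Section~\ref{sec:flat} introduces flat flows. In Section~\ref{sec:facet} we prove finite-time faceting for the discrete scheme, uniformly in the time step. In Section~\ref{sec:ode} we pass to \eqref{taylor} and prove Theorem~\ref{THM:2}. Section~\ref{sec:approach} shows that every flow comes close to a union of Wulff shapes at suitable times, and Section~\ref{sec:main} combines these results. Two technical proofs are given in the appendix.

\section{Polytopes near the Wulff shape}
\label{sec:geo}

In this section we study $P(h)$ for $h$ near $(1,\dots,1)$. We identify $s\in\R$ with $(s,\dots,s)\in\R^I$ and write $\|h\|:=\max_i|h_i|$ and $\bpsi:=(\psi_1,\dots,\psi_I)$. Inequalities between vectors are componentwise. Let $\vol(h):=|P(h)|$ and $S(h):=\per_\phi(P(h))=\sum_iA_i(h)$.

Let $\phi_i(p):=\max_{w\in W_i}w\cdot p\le\phi(p)$, and fix $w_i$ in the relative interior of $W_i$. For a bounded set $A$ of finite perimeter in a hyperplane orthogonal to $p_i$, we define
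$$
\per_i(A):=\int_{\partial^*A}\phi_i(\nu_A)\,d\H^{n-1}.
$$
This does not change if we subtract $w_i\cdot p$ from $\phi_i(p)$. So $\per_i$ is the $n$-dimensional anisotropic perimeter with Wulff shape $W_i-w_i$. It is lower semicontinuous and submodular, it satisfies $\per_i(F_i(h))=\kappa_i(h)|F_i(h)|_n$, and the Wulff inequality reads
\begin{equation}
\label{eqn:wulff}
\per_i(A)\ge n\big(|W_i|_n/|A|_n\big)^{1/n}|A|_n\quad\hbox{ if }|A|_n>0 .
\end{equation}
We refer to \cite{Mag12} for these and other standard facts about sets of finite perimeter.

\begin{lem}
\label{lem:poly}
There is $\e_0\in(0,1)$ such that the following holds for $\|h-1\|\le\e_0$.
\begin{itemize}
\item[(a)] All $F_i(h)$ have positive area. If some of them have a common point, so do the corresponding facets $W_i$.
\item[(b)] $P(h+s)=P(h)+sW$ for all $s\ge0$.
\item[(c)] $A_i$ and $\kappa_i$ are Lipschitz, $\kappa_i(1)=n$, $\partial_i\vol=A_i$ and $\partial_iS=A_i\kappa_i$.
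\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows by continuity and compactness. In (b) the inclusion $\supset$ is clear. Given $p\in\Rn$, let $x$ maximize $p\cdot x$ on $\overline{P(h)}$. Then $p=\sum c_ip_i$ with $c_i\ge0$, where the sum runs over those $i$ with $x\in F_i(h)$. By (a) the corresponding $W_i$ share a point $w$. Then $p\cdot(x+sw)=\sum c_i(h_i+s)\ge\sup_{y\in P(h+s)}p\cdot y$, which proves (b).

Next, $F_i(h)-h_iw_i=\{y\in p_i^\perp:y\cdot p_j\le h_j-h_iw_i\cdot p_j\hbox{ for }j\ne i\}$, and the right-hand sides are bounded below by a positive constant if $\e_0$ is small. Hence
$$
F_i(h')-h'_iw_i\subset(1+C\|h-h'\|)(F_i(h)-h_iw_i).
$$
As $|\cdot|_n$ and $\per_i$ are homogeneous and monotone on convex sets, $A_i$ and $\kappa_i$ are Lipschitz. The identities $\kappa_i(1)=n$ and $\partial_i\vol=A_i$ are elementary. Finally $F_i(h+s)=F_i(h)+sW_i$ by (b), so $\partial_iS=\sum_j\partial_i\partial_j\vol=\sum_j\partial_jA_i=A_i\kappa_i$ in distributions. The last function is continuous, so the identity holds classically.
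\end{proof}

The next lemma is the source of the extra speed. Its part (c) says that the facets are calibrable; compare the criteria for convex facets in \cite{BNP01,CCMN08}.

\begin{lem}
\label{lem:gain}
There is $\e_1\in(0,\e_0)$ such that, for $\|h-1\|\le\e_1$ and $A\subset F:=F_i(h)$,
\begin{itemize}
\item[(a)] $\per_i(A)\ge(n+\frac16)|A|_n$ if $|A|_n\le\frac34|W_i|_n$;
\item[(b)] $\per_i(F)-\per_i(A)\le(n-\frac16)|F\setminus A|_n$ if $|F\setminus A|_n\le\frac34|W_i|_n$;
\item[(c)] $\per_i(A)\ge\kappa_i(h)|A|_n$, or equivalently $\per_i(F)-\per_i(A)\le\kappa_i(h)|F\setminus A|_n$.
\end{itemize}
\end{lem}

\begin{proof}
Part (a) follows from \eqref{eqn:wulff} and $n(4/3)^{1/n}\ge n+\log(4/3)>n+\frac16$.

To show (b), fix $r<1$ with $r^n\ge\frac{15}{16}$ and $(n-\frac15)/r\le n-\frac16$. If $\e_1\le(1-r)\e_0$, Lemma~\ref{lem:poly}(b) gives $P(h)=(1-r)P(1+\frac{h-1}{1-r})+rW$. Hence $F=K+rW_i$ for a compact convex set $K$. Let $G=y+rW_i$ with $y\in K$, and note that $\theta:=|G\cap A|_n/|G|_n\ge\frac15$. By submodularity, \eqref{eqn:wulff} and $\theta^{-1/n}\ge1+(1-\theta)/n$,
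\begin{align*}
\per_i(A\cup G)-\per_i(A)&\le\per_i(G)-\per_i(G\cap A)\le\frac nr(1-\theta^{1-1/n})|G|_n\\
&\le\frac{n-\theta}{r}|G\setminus A|_n\le(n-\tfrac16)|G\setminus A|_n .
\end{align*}
The set $A\cup G$ again satisfies the assumption of (b). We repeat the step for a sequence of points $y$ that is dense in $K$. The resulting sets increase to $F$ up to a null set, so (b) follows by summation and lower semicontinuity.

Lastly, decrease $\e_1$ so that $|F|_n\le\frac32|W_i|_n$ and $|\kappa_i(h)-n|\le\frac16$. Then one of (a) and (b) applies to any $A$, and either one implies (c).
\end{proof}

We transfer these inequalities to $\Rn$ by slicing.

\begin{lem}
\label{lem:slice}
Let $E\subset\Rn$ be a bounded set of finite perimeter.
\begin{itemize}
\item[(a)] For almost every $a\in\R$,
$$
\per_\phi(E)-\per_\phi(E\cap\{x\cdot p_i<a\})\ge\frac1{|p_i|}\int_a^\infty\per_i(E\cap\{x\cdot p_i=s\})\,ds .
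$$
\item[(b)] If $\sigma>0$, $\|h-1\|+\sigma\le\e_0$ and $P(h)\subset E$, then
$$
\per_\phi(E\cup P(h+\sigma))-\per_\phi(E)\le\sum_i\frac1{|p_i|}\int_0^\sigma\big[\per_i(F_i(h+s))-\per_i(F_i(h+s)\cap E)\big]\,ds .
$$
\end{itemize}
\end{lem}

\begin{proof}
The function $\phi_i(p)-w_i\cdot p$ depends only on the projection of $p$ to $p_i^\perp$. So for any bounded set $B$ of finite perimeter, the coarea formula on $\partial^*B$ gives
\begin{equation}
\label{eqn:coarea}
\int_{\partial^*B}\phi_i(\nu_B)\,d\H^n=\frac1{|p_i|}\int_\R\per_i(B\cap\{x\cdot p_i=s\})\,ds .
\end{equation}
Part (a) follows with $B=E\cap\{x\cdot p_i>a\}$, since $\phi\ge\phi_i$ and $\phi_i(-p_i)=-\phi(p_i)$.

For (b), let $P:=P(h+\sigma)$ and let $C_i$ be the open convex set where $x\cdot p_i-h_i>x\cdot p_j-h_j$ for all $j\ne i$. For $A\subset P$ consider the measure
$$
\Delta_A:=\phi(\nu_A)\,\H^n\llcorner\partial^*A-\sum_i\phi_i(\nu_{A\cap C_i})\,\H^n\llcorner\partial^*(A\cap C_i).
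$$
It is nonnegative in each $C_i$. It is also nonnegative on $\partial C_i\cap\partial C_j$, because the normal of $A\cap C_i$ there is a positive multiple of $p_j-p_i$, and $\phi_i(p_j-p_i)\le0$. Equality holds in the last inequality if $W_i$ meets $W_j$. By Lemma~\ref{lem:poly}(a) this is the case for all interfaces that meet $\overline P\setminus P(h)$. Moreover $\phi(\nu_P)=\phi_i(\nu_P)$ on $F_i(h+\sigma)$. Thus $\Delta_P$ is concentrated on the open set $P(h)$, where it agrees with $\Delta_{E\cap P}$. It follows that $\Delta_P(\Rn)\le\Delta_{E\cap P}(\Rn)$. By \eqref{eqn:coarea}, this says that $\per_\phi(P)-\per_\phi(E\cap P)$ is at most the right-hand side in (b). We conclude by submodularity.
\end{proof}

\begin{lem}
\label{lem:double}
There is $\e_2>0$ such that, if $P(1-\e_2)\subset E\subset P(1+\e_2)$ and $\per_\phi(E)\le\per_\phi(W)+\e_2$, then for each $i$
$$
\H^n\big(\{x\in\partial^*E:x\cdot p_i\ge1-\e_2,\ \nu_E(x)=p_i/|p_i|\}\big)<\tfrac32|W_i|_n .
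$$
\end{lem}

\begin{proof}
Otherwise there are counterexamples with $\e_2\to0$ and a fixed $i$. Lower semicontinuity in $\{x\cdot p_i<1-s\}$ yields $\per_\phi(W)\ge\frac32A_i(1)+\per_\phi(W;\{x\cdot p_i<1-s\})$ for all $s>0$. As $s\to0$, the right-hand side tends to $\per_\phi(W)+\frac12A_i(1)$, a contradiction.
\end{proof}

\section{Flat flows}
\label{sec:flat}

In this section we recall the scheme and its basic estimates. Let $\psi^\circ$ be the gauge of $W_\psi$ and let
$$
\sd_E(x):=\inf_{y\in E}\psi^\circ(x-y)-\inf_{y\notin E}\psi^\circ(y-x).
$$
This function decreases as $E$ grows, and it equals $(x\cdot p_i-a)/\psi_i$ for $E=\{x\cdot p_i<a\}$. Moreover,
\begin{equation}
\label{eqn:sd}
\sd_E(x+y)\le\sd_E(x)+\psi^\circ(y),\qquad\sd_{E+\rho W_\psi}\le\sd_E-\rho\quad\hbox{ for }\rho\ge0 .
\end{equation}

For a small time step $\tau>0$ let $t_k:=k\tau$ and $E_0:=\Om_0$. Given $E_{k-1}$, set $v_k:=\sd_{E_{k-1}}/\tau$ and let $E_k$ be any minimizer of
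\begin{equation}
\label{eqn:scheme}
\per_\phi(E)+\int_Ev_k\,dx+\tau^{-1/2}\big||E|-m\big| ,
\end{equation}
represented by its points of density one. Minimizers exist because $v_k$ is coercive. We write
$$
\En_k:=\per_\phi(E_k)+\tau^{-1/2}\big||E_k|-m\big|,\qquad\|v_k\|_2:=\|v_k\|_{L^2(\partial E_k)} .
$$
The following estimates are of the type found in \cite{LS95,MSS16}. We prove them in our setting in Appendix~\ref{sec:app}.

\begin{lem}
\label{lem:basic}
There are $c,C>0$, depending only on $\phi$ and $\psi$, such that for $k\ge1$:
\begin{itemize}
\item[(a)] $\{\sd_{E_{k-1}}<-C\sqrt\tau\}\subset E_k\subset\{\sd_{E_{k-1}}\le C\sqrt\tau\}$.
\item[(b)] $E_k$ is open and $\H^n(\partial E_k\setminus\partial^*E_k)=0$. For $x\in\partial E_k$ and $r\le c\sqrt\tau$, both $B_r(x)\cap E_k$ and $B_r(x)\setminus E_k$ have volume at least $cr^N$, and $cr^n\le\H^n(\partial E_k\cap B_r(x))\le Cr^n$.
\item[(c)] $c\tau\|v_k\|_2^2\le\int_{E_k\Delta E_{k-1}}|v_k|\,dx\le\En_{k-1}-\En_k$.
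\item[(d)] $|E_k\Delta E_j|\le C\En_0|t_k-t_j|^{1/2}$ for $j\ge1$.
\end{itemize}
\end{lem}

\begin{DEF}
\label{def:flat}
A family $(\Om_t)_{t\ge0}$ is a \emph{flat flow} of \eqref{model} if $|E_{\lfloor t/\tau\rfloor}\Delta\Om_t|\to0$ locally uniformly in $t$ along some sequence $\tau\to0$.
\end{DEF}

Flat flows exist by Lemma~\ref{lem:basic} and the bound in Lemma~\ref{lem:diam} below. They satisfy $|\Om_t|=m$, and identities for $\Om_t$ are understood up to null sets. When a flat flow is given, $\tau$ always belongs to its defining sequence. By Helly's theorem we may assume that $\En_{\lfloor t/\tau\rfloor}\to e(t)$ for all $t$. The function $e$ is nonincreasing, and by the Wulff inequality
\begin{equation}
\label{eqn:einf}
N|W|^{1/N}m^{n/N}\le e_\infty:=\lim_{t\to\infty}e(t)\le\per_\phi(\Om_0).
\end{equation}

Since $\per_\phi$ has no linear first variation, we define the multiplier $\lam_k$ through dilations:
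\begin{equation}
\label{eqn:lam}
N|E_k|\lam_k:=n\per_\phi(E_k)+\int_{\partial E_k}v_k\,x\cdot\nu\,d\H^n .
\end{equation}

\begin{lem}
\label{lem:lam}
Let $k\ge1$ and let $\tau$ be small.
\begin{itemize}
\item[(a)] As $|F\Delta E_k|\to0$, with $\tau$ and $k$ fixed and $F$ contained in a fixed ball,
\begin{equation}
\label{eqn:EL}
\per_\phi(F)-\per_\phi(E_k)\ge\int(\chi_F-\chi_{E_k})(\lam_k-v_k)\,dx-o(|F\Delta E_k|).
\end{equation}
\item[(b)] $|\lam_k|\le\tau^{-1/2}$, with equality if $|E_k|\ne m$.
\item[(c)] $|\lam_k|\le C_0(1+\|v_k\|_2)$. Moreover, $|E_k|=m$ if $\En_{k-1}-\En_k\le c_0$.
\end{itemize}
Here $c_0,C_0>0$ depend only on $\phi$, $\psi$, $m$ and an upper bound for $\per_\phi(\Om_0)$.
\end{lem}

\begin{proof}
Let $J(F):=\per_\phi(F)+\int_Fv_k$. Then
$$
\frac d{d\theta}J(\theta F)=n\theta^{n-1}\per_\phi(F)+\frac1\theta\int_{\theta F}\dv(v_kx)\,dx,
$$
which equals $N|E_k|\lam_k$ for $F=E_k$ and $\theta=1$. Comparing $E_k$ with its dilations gives (b).

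In (a) it suffices to consider sets with $J(F)\le J(E_k)+\lam_k(|F|-|E_k|)$. For these, $\per_\phi(F)\to\per_\phi(E_k)$ by lower semicontinuity. With $\theta:=(|E_k|/|F|)^{1/N}$, minimality yields
$$
J(E_k)\le J(\theta F)=J(F)+(\theta-1)(N|E_k|\lam_k+o(1))=J(F)-(\lam_k+o(1))(|F|-|E_k|).
$$

For (c), the relative isoperimetric inequality provides a unit cube $Q$ with $|E_k\cap Q|\ge c$. Let $X$ be the gradient of the Newtonian potential of a smooth bump function, so that $\dv X\ge\chi_Q$ and $\|X\|_{C^1}\le C$. We use \eqref{eqn:EL} with $F=(\mathrm{id}+sX)(E_k)$ and let $s\to0\pm$. This gives $c|\lam_k|\le C\per_\phi(E_k)+C\int_{\partial E_k}|v_k|$, and hence the first claim. The second follows from the first, (b) and Lemma~\ref{lem:basic}(c).
\end{proof}

\section{Faceting of the discrete flow}
\label{sec:facet}

This section contains the main step: near separated Wulff shapes, the discrete flow becomes a union of polytopes within a time that is bounded independently of $\tau$.

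\begin{thm}
\label{thm:facet}
Let $m=\ell|RW|$ and $\eta>0$. There are $\e,\vartheta,\tau_0,C>0$, depending only on $\phi,\psi,\ell,R,\eta$ and satisfying $C(\e+\tau_0)\le\vartheta/4$, such that the following holds for $\tau\le\tau_0$. Let the sets $x_\alpha+RW$, $1\le\alpha\le\ell$, have mutual distances at least $\eta$. Suppose that
\begin{equation}
\label{eqn:trap}
\bigcup_\alpha\big(x_\alpha+P(h^\alpha-\gamma)\big)\subset E_{k_0}\subset\bigcup_\alpha\big(x_\alpha+P(h^\alpha)\big),\qquad\|h^\alpha-R\|\le\e,\quad0\le\gamma\le\e,
\end{equation}
and that $|E_k|=m$ and $\per_\phi(E_k)\le\ell\per_\phi(RW)+\e$ for $0\le t_k-t_{k_0}\le\vartheta$.

Then for $C(\gamma+\tau)\le t_k-t_{k_0}\le\vartheta$ we have $E_k=\bigcup_\alpha(x_\alpha+P(a^\alpha_k))$, where $\|a_k^\alpha-h^\alpha\|\le C(\gamma+t_k-t_{k_0})$. Moreover,
\begin{equation}
\label{eqn:dode}
|\lam_k|\le C\quad\hbox{ and }\quad\Big|\frac{a^\alpha_{k,i}-a^\alpha_{k-1,i}}\tau-\psi_i\big(\lam_k-\kappa_i(a^\alpha_k)\big)\Big|\le C\sqrt\tau .
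\end{equation}
\end{thm}

\subsection{Contact from outside and from inside}

We first estimate the discrete velocity $v_k$ in terms of the size of contact sets.

\begin{lem}
\label{lem:out}
Let $E'$ be $E_k$, or a nonempty part of $E_k$ at positive distance from the rest. Let $a:=\sup_{E'}x\cdot p_i$ and $\Gamma:=\overline{E'}\cap\{x\cdot p_i=a\}$. Then $|\Gamma|_n>0$ and
$$
\min_\Gamma v_k\le\lam_k-n\big(|W_i|_n/|\Gamma|_n\big)^{1/n}.
$$
If $E'\subset P(h)$ with $h_i=a$ and $\|h-1\|<\e_1$, then also $\min_\Gamma v_k\le\lam_k-\kappa_i(h)$.
\end{lem}

\begin{proof}
The cap $B:=E'\cap\{x\cdot p_i>a-\sigma\}$ has positive volume, and it lies in any given neighborhood of $\Gamma$ for small $\sigma$. By \eqref{eqn:EL},
$$
\per_\phi(E_k)-\per_\phi(E_k\setminus B)\le\big(\lam_k-\min_\Gamma v_k+o(1)\big)|B|\quad\hbox{ as }\sigma\to0 .
$$
Given $\theta>|\Gamma|_n$, all slices of $B$ have area at most $\theta$ for small $\sigma$. By Lemma~\ref{lem:slice}(a) and \eqref{eqn:wulff}, the left-hand side is at least $n(|W_i|_n/\theta)^{1/n}|B|$ for almost every such $\sigma$. This proves the first claim. In the second case each slice lies in a facet $F_i(h')$ with $\|h'-h\|\le\sigma$, and we use Lemma~\ref{lem:gain}(c) instead of \eqref{eqn:wulff}.
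\end{proof}

\begin{lem}
\label{lem:in}
Let $\|h-1\|<\e_1$ and $y+P(h)\subset E_k$. Suppose that $y+\partial P(h)$ meets $\partial E_k$, and that $\lam_k-v_k>n-\frac16$ on $y+\partial P(h)$. Then there is $i$ such that $|(y+F_i(h))\cap\partial E_k|_n\ge\frac34|W_i|_n$ and
\begin{equation}
\label{eqn:in}
\tfrac34|W_i|_n\,(\mu-\kappa_i(h))\le\int_{y+F_i(h)}(\mu-\lam_k+v_k)_+\,d\H^n\quad\hbox{ for all }\mu\in\R .
\end{equation}
\end{lem}

\begin{proof}
We may take $y=0$. By Lemma~\ref{lem:basic}(b), the set $P(h+\sigma)\setminus E_k$ has positive volume for all $\sigma>0$. Its slices are $B_{i,s}:=F_i(h+s)\setminus E_k$ with $0<s<\sigma$. Combine Lemma~\ref{lem:slice}(b) with \eqref{eqn:EL} for $F=E_k\cup P(h+\sigma)$. Slices of zero area contribute to neither side. Hence there are $i$ and $s\in(0,\sigma)$ with $|B_{i,s}|_n>0$ and
$$
\int_{B_{i,s}}(\lam_k-v_k-o(1))\,d\H^n\le\per_i(F_i(h+s))-\per_i(F_i(h+s)\setminus B_{i,s}),
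$$
where $o(1)\to0$ as $\sigma\to0$. For small $\sigma$ the integrand exceeds $n-\frac16$, so Lemma~\ref{lem:gain}(b) forces $|B_{i,s}|_n>\frac34|W_i|_n$. By Lemma~\ref{lem:gain}(c),
$$
(\mu-\kappa_i(h)-o(1))|B_{i,s}|_n\le\int_{F_i(h+s)}(\mu-\lam_k+v_k)_+\,d\H^n .
$$
Let $\sigma\to0$ along a sequence on which $i$ is constant. Since $E_k$ is open, $B_{i,s}$ eventually lies in any neighborhood of $F_i(h)\cap\partial E_k$, and both claims follow.
\end{proof}

\subsection{Rounded barriers}

Our inner barriers are the sets
$$
\hP(b,\rho):=P(b-\rho\bpsi)+\rho W_\psi\subset P(b),\qquad\rho\ge0 .
$$
They decrease as $\rho$ increases. If $\|b-\rho\bpsi-1\|\le\e_0$, the supremum of $x\cdot p_i$ over $\hP(b,\rho)$ is $b_i$.

Fix $\delta\in(0,\frac19)$ so small that, whenever $\|h-1\|,\|h'-1\|\le\e_0$,
\begin{equation}
\label{eqn:delta}
h\le h'+2\delta\tau\bpsi\quad\hbox{ implies }\quad\sd_{P(h')}\le\tau/6\ \hbox{ on }\overline{P(h)} .
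\end{equation}
This is possible since $P(h)\subset(1+C\delta\tau)P(h')$. Next fix $\e_3>0$ with $3\e_3\le\min\{\e_1,\e_2\}$ and
\begin{equation}
\label{eqn:kappa}
|\kappa_i(h)-n|\le\delta/4\quad\hbox{ for }\|h-1\|\le2\e_3 .
\end{equation}
We call a pair $(b,\rho)$ \emph{admissible} if $\rho\ge0$ and $\|b-1\|+\rho\max_{i,\pm}\psi(\pm p_i)\le\e_3$.

\begin{prop}
\label{prop:step}
Let $\tau$ be small, and let $(b',\rho')$ and $(b,\rho)$ be admissible pairs with
$$
\rho=\big(\rho'+\tau(\lam_k-n-\delta)\big)_+,\qquad b_i\le b_i'+\tau\psi_i(\lam_k-\mu_i),\qquad|\mu_i-n|\le\delta .
$$
If $\hP(b',\rho')\subset E_{k-1}$ but $\hP(b,\rho)\not\subset E_k$, then there is $i$ for which both of the following hold.
\begin{itemize}
\item[(i)] $\mu_i\le\kappa_i(b-\rho\bpsi)+C\sqrt\tau$, where $C=C(\phi,\psi)$.
\item[(ii)] For some $s\in[1-\e_2,b_i)$, the set $\{x\in\partial^*E_k\cap\overline{P(b)}:x\cdot p_i=s,\ \nu(x)=p_i/|p_i|\}$ has area at least $\frac34|W_i|_n$.
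\end{itemize}
\end{prop}

\begin{proof}
Set $\rho'':=\rho-\tau(\lam_k-n-\delta)$. By Lemma~\ref{lem:lam}(b) we have $\rho'\le\rho''\le\rho'+C\sqrt\tau$. In particular $\hP(b',\rho'')\subset E_{k-1}$. Let $h':=b'-\rho''\bpsi$ and $h:=b-\rho\bpsi$. Then
$$
h_i\le h_i'+\tau\beta_i\psi_i,\quad\hbox{ where }\beta_i:=n+\delta-\mu_i\in[0,2\delta].
$$
For $x\in\Rn$ and $y\in\rho W_\psi$, \eqref{eqn:sd} gives $\tau v_k(x+y)\le\sd_{P(h')}(x)+\rho-\rho''$, that is,
\begin{equation}
\label{eqn:force}
\lam_k-v_k(x+y)\ge n+\delta-\tau^{-1}\sd_{P(h')}(x).
\end{equation}
The right-hand side no longer involves $\lam_k$.

On $P(h-\sigma\bpsi)$ with $\sigma\ge2\delta\tau$ we have $\sd_{P(h')}\le2\delta\tau-\sigma$. Thus \eqref{eqn:force} and Lemma~\ref{lem:basic}(a) imply $P(h-\sigma\bpsi)+\rho W_\psi\subset E_k$ for $\sigma=C\sqrt\tau$. Let $\sigma^*$ be the least $\sigma\ge0$ for which this inclusion holds, and let $h^*:=h-\sigma^*\bpsi$. By assumption $\sigma^*>0$. Hence there is $y\in\rho W_\psi$ such that $y+P(h^*)\subset E_k$ and $y+\partial P(h^*)$ meets $\partial E_k$. By \eqref{eqn:delta} and \eqref{eqn:force}, we have $\lam_k-v_k>n-\frac16$ on $y+\partial P(h^*)$.

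Let $i$ be the index given by Lemma~\ref{lem:in}. Its contact set lies at the height $s=h_i^*+y\cdot p_i$, and $1-3\e_3\le s\le b_i-\sigma^*\psi_i$. Almost all of its points belong to $\partial^*E_k$ and have normal $p_i/|p_i|$, because $y+P(h^*)\subset E_k$. This proves (ii).

To show (i), choose $q\in W_\psi$ with $q\cdot p_i=\psi_i$. If $x\in F_i(h^*)$ and $x\cdot p_j\le h_j^*-C\tau$ for all $j\ne i$, then $x-\tau\beta_iq\in\overline{P(h')}$, and so $\sd_{P(h')}(x)\le\tau\beta_i$. At such points \eqref{eqn:force} gives $\mu_i-\lam_k+v_k(x+y)\le0$. The rest of $F_i(h^*)$ has area at most $C\tau$, and there $\mu_i-\lam_k+v_k(x+y)\le\frac16$. Hence \eqref{eqn:in} yields $\mu_i\le\kappa_i(h^*)+C\tau$. Since $\|h^*-h\|\le C\sqrt\tau$, we conclude.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:facet}.}

The scheme is invariant under parabolic scaling, so we may assume $R=1$. We also relabel the steps so that $k_0=0$. Near $x_\alpha+W$ we use coordinates centered at $x_\alpha$, and we often omit the index $\alpha$. The constants $C$ below do not depend on $\vartheta,\e,\tau_0$. We choose first $\vartheta$ and then $\e,\tau_0$ small.

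Let $E_k^\alpha$ be the part of $E_k$ within distance $\eta/4$ of $x_\alpha+W$, and let $a_{k,i}:=\sup_{E_k^\alpha}x\cdot p_i$. Since $h-\gamma\le a_0\le h$, we may replace $h$ by $a_0$ in \eqref{eqn:trap}. In particular,
\begin{equation}
\label{eqn:vol0}
\sum_\alpha\vol(a_0^\alpha-\gamma)\le m\le\sum_\alpha\vol(a_0^\alpha).
\end{equation}
We define the following numbers, which are the same for all $\alpha$:
$$
X_k:=\tau\sum_{j=1}^k(\lam_j-n),\qquad\rho_k:=X_k-\delta t_k-\min_{0\le j\le k}(X_j-\delta t_j),\qquad g_k:=\Big(\frac\gamma{\min_i\psi_i}-\frac{\delta t_k}2\Big)_+ .
$$
Note that $\rho_0=0$ and $\rho_k=(\rho_{k-1}+\tau(\lam_k-n-\delta))_+$. Finally, set
$$
\ub_k:=a_0-\gamma+(X_k-\delta t_k)\bpsi,\qquad\ob_k:=a_0+(X_k+\delta t_k)\bpsi .
$$

\medskip

\emph{Step 1: the flow stays near the initial polytopes.} We claim that for $t_k\le\vartheta$
\begin{equation}
\label{eqn:rough}
E_k=\bigcup_\alpha E_k^\alpha,\qquad\hP(\ub_k,\rho_k)\subset E_k^\alpha,\qquad\ub_k\le a_k\le\ob_k,\qquad|X_k|+\rho_k\le C(\gamma+t_k).
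\end{equation}
This holds for $k=0$. Assume it up to $k-1$. Since $\tau|\lam_k|\le\sqrt\tau$, the pairs $(\ub_{k-1},\rho_{k-1})$ and $(\ub_k,\rho_k)$ are admissible. We apply Proposition~\ref{prop:step} to them with $\mu_i=n+\delta$. Property (i) is ruled out by \eqref{eqn:kappa}, so $\hP(\ub_k,\rho_k)\subset E_k$ and $a_k\ge\ub_k$.

By Lemma~\ref{lem:basic}(a), $E_k$ is the union of the sets $E_k^\alpha\subset P(a_{k-1}+C\sqrt\tau)$. On $\partial E_k^\alpha$ we have $\tau v_k=\sd_{E_{k-1}^\alpha}\ge(x\cdot p_i-a_{k-1,i})/\psi_i$. With $\Gamma_i:=\partial E_k^\alpha\cap\{x\cdot p_i=a_{k,i}\}$, Lemma~\ref{lem:out} therefore gives
\begin{align}
\label{eqn:up1}
a_{k,i}-a_{k-1,i}&\le\tau\psi_i(\lam_k-\kappa_i(a_k))\le\tau\psi_i(\lam_k-n+\delta/4),\\
\label{eqn:up2}
a_{k,i}-a_{k-1,i}&\le\tau\psi_i(\lam_k-n-\tfrac16)\qquad\hbox{ if }|\Gamma_i|_n\le\tfrac34|W_i|_n .
\end{align}
In particular $a_k\le\ob_k$.

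It remains to bound $X_k$ and $\rho_k$. From $m\le\sum_\alpha\vol(\ob^\alpha_j)$ and \eqref{eqn:vol0} we get $X_j+\delta t_j\ge-g_0$ for all $j\le k$. Hence
\begin{equation}
\label{eqn:core}
\ub_k-\rho_k\bpsi=a_0-\gamma+\min_{0\le j\le k}(X_j-\delta t_j)\bpsi\ge a_0-C(\gamma+t_k).
\end{equation}
Since $W_\psi\supset cW$, Lemma~\ref{lem:poly}(b) shows that $E_k^\alpha\supset P(\ub_k-\rho_k\bpsi+c\rho_k)$. Now $|E_k|=m$, \eqref{eqn:vol0} and \eqref{eqn:core} imply $\rho_k\le C(\gamma+t_k)$. Also $-g_0-\delta t_k\le X_k\le\rho_k+\delta t_k$. These constants do not depend on the one in the induction hypothesis, so \eqref{eqn:rough} follows.

By \eqref{eqn:rough}, all pairs used below are admissible. Moreover, the Wulff inequality gives $\per_\phi(E_k^\alpha)\ge\per_\phi(W)-C(\e+\vartheta)$ for each $\alpha$. Together with the bound on $\per_\phi(E_k)$, this shows that each $E_k^\alpha$ satisfies the assumptions of Lemma~\ref{lem:double}.

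\medskip

\emph{Step 2: the gap closes.} We claim that
\begin{equation}
\label{eqn:gap}
\hP(a_k-g_k\bpsi,\rho_k)\subset E_k^\alpha\subset P(a_k)\quad\hbox{ for }t_k\le\vartheta .
\end{equation}
Only the first inclusion needs proof, and it holds for $k=0$. Assume it for $k-1$, and set $b':=a_{k-1}-g_{k-1}\bpsi$, $b:=a_k-g_k\bpsi$ and
$$
\mu_i:=n+\delta\ \hbox{ if }|\Gamma_i|_n\le\tfrac34|W_i|_n,\qquad\mu_i:=n-\delta\ \hbox{ otherwise}.
$$
Since $g_{k-1}-g_k\le\delta\tau/2$ and $\delta<\frac19$, the bounds \eqref{eqn:up1} and \eqref{eqn:up2} give $b_i\le b_i'+\tau\psi_i(\lam_k-\mu_i)$. Suppose that $\hP(b,\rho_k)\not\subset E_k$, and let $i$ be the index from Proposition~\ref{prop:step}. By (i) and \eqref{eqn:kappa} we have $\mu_i=n-\delta$, so $|\Gamma_i|_n>\frac34|W_i|_n$. The normal of $E_k$ is $p_i/|p_i|$ almost everywhere on $\Gamma_i$. By (ii) there is a second piece of $\partial^*E_k^\alpha$ with this normal and with area at least $\frac34|W_i|_n$, at a height $s<b_i\le a_{k,i}$. This contradicts Lemma~\ref{lem:double}, and \eqref{eqn:gap} follows.

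\medskip

\emph{Step 3: the rounding disappears.} Let $k_1$ be the first index with $g_{k_1}=0$, so that $t_{k_1}\le C\gamma+\tau$. Let $c_k:=a_k-\rho_k\bpsi$. By \eqref{eqn:gap}, $P(c_k)\subset E_k^\alpha$ for $k\ge k_1$.

For $k>k_1$ we apply Proposition~\ref{prop:step} with $(b',\rho')=(a_{k-1},\rho_{k-1})$ and
$$
\mu_i=\kappa_i(c_{k-1})+C'\sqrt\tau,\qquad b_i=b_i'+\tau\psi_i(\lam_k-\mu_i).
$$
For small $\tau$ we have $\|b-\rho_k\bpsi-c_{k-1}\|\le C\sqrt\tau$ with $C$ independent of $C'$. So (i) is impossible if $C'$ is large. Thus $\hP(b,\rho_k)\subset E_k$, and
\begin{equation}
\label{eqn:low}
a_{k,i}-a_{k-1,i}\ge\tau\psi_i\big(\lam_k-\kappa_i(c_{k-1})-C'\sqrt\tau\big)\ge\tau\psi_i(\lam_k-n-\delta/2).
\end{equation}
If $\rho_k>0$, then $\rho_k-\rho_{k-1}=\tau(\lam_k-n-\delta)$. Therefore
\begin{equation}
\label{eqn:grow}
\rho_k>0\quad\hbox{ implies }\quad c_k^\alpha\ge c_{k-1}^\alpha+\tfrac12\delta\tau\bpsi\ \hbox{ for all }\alpha .
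\end{equation}
By \eqref{eqn:core}, $c_{k_1}\ge a_0-C(\gamma+\tau)$. On the other hand $\sum_\alpha\vol(c_k^\alpha)\le m\le\sum_\alpha\vol(a_0^\alpha)$. So \eqref{eqn:grow} shows that $\rho_{k_2}=0$ for some $k_2\ge k_1$ with $t_{k_2}\le C(\gamma+\tau)$. We may assume that this is less than $\vartheta/4$.

If $k>k_1$ and $\rho_{k-1}=0$, then $E_{k-1}^\alpha=P(c_{k-1})$ by \eqref{eqn:gap}. If we had $\rho_k>0$, then \eqref{eqn:grow} would give $|E_k|>|E_{k-1}|$, which is false. Hence $\rho_k=0$ and $E_k^\alpha=P(a_k)$ for all $k\ge k_2$.

Let $k>k_2$. Then $\lam_k\le n+\delta$, because $\rho_k=\rho_{k-1}=0$. Also $\lam_k\ge n-\delta/4$, since otherwise the volume would decrease by \eqref{eqn:up1}. Now \eqref{eqn:dode} follows from \eqref{eqn:up1} and \eqref{eqn:low}, and the bound on $a_k-h$ follows from \eqref{eqn:rough}.
\hfill$\Box$

\section{Taylor's system and the proof of Theorem~\ref{THM:2}}
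\label{sec:ode}

In this section we pass to the limit $\tau\to0$ and continue the polytopal solution for all times. A union of several Wulff shapes is unstable, so we need a lower bound on the limit energy.

\begin{prop}
\label{prop:trap}
Let $\ell,R,\eta$ be as in Theorem~\ref{thm:facet}. There is $\e'>0$ with the following property. Let $(\Om_t)$ be a flat flow with $e_\infty\ge\ell\per_\phi(RW)$. Suppose that along a subsequence of time steps there are $k_0=k_0(\tau)$ with
$$
t_{k_0}\to t_*,\qquad|E_{k_0}|=m,\qquad\per_\phi(E_{k_0})\le\ell\per_\phi(RW)+\e'.
$$
Suppose also that \eqref{eqn:trap} holds with $\e'$ in place of $\e$, with $\gamma$ independent of $\tau$, and with shapes $x_\alpha+RW$ at mutual distances at least $\eta$. Then Theorem~\ref{THM:1}{\rm(a)} holds with $T=t_*+C\gamma$.
\end{prop}

As in \cite{JMPS23,Kim26}, the exponential rate comes from a {\L}ojasiewicz inequality.

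\begin{lem}
\label{lem:loj}
If $h^1,\dots,h^\ell$ are close to $R$ and $\sum_\alpha\vol(h^\alpha)=\ell|RW|$, then for all $\lam\in\R$
$$
\sum_\alpha S(h^\alpha)-\ell\per_\phi(RW)\le C\sum_{\alpha,i}\big(\kappa_i(h^\alpha)-\lam\big)^2 .
$$
\end{lem}

\begin{proof}
We may assume $R=1$. Let $r(h):=(\vol(h)/|W|)^{1/N}$ and $\Phi(h):=S(h)-N|W|r(h)^n\ge0$. By Lemma~\ref{lem:poly}(c), $\partial_i\Phi=A_i(\kappa_i-n/r)$. We first show that
\begin{equation}
\label{eqn:loj}
\Phi\le C|\nabla\Phi|^2\quad\hbox{ near }1 .
\end{equation}
Let $L\subset\R^I$ be spanned by $1$ and the vectors $(p_i\cdot x)_i$, $x\in\Rn$. Since $\Phi$ is homogeneous and invariant under translations of $P(h)$, it suffices to consider $h=1+tf$, where $f\perp L$ is a unit vector and $t\ge0$ is small. By Lemma~\ref{lem:poly}(b),
$$
P(1+tf)=(1-t/\e_0)W+(t/\e_0)P(1+\e_0f)\quad\hbox{ for }0<t\le\e_0.
$$
So $\vol(1+tf)$ and $S(1+tf)$ are polynomials in $t$, whose coefficients are given by mixed volumes and are bounded uniformly in $f$. Thus $g(t):=\Phi(1+tf)$ is uniformly bounded in $C^3$. Moreover $g(0)=g'(0)=0$, as $\Phi$ is minimal at $1$.

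The quantitative Wulff inequality \cite{FMP10} gives $\Phi(h)\ge c\min_x|P(h)\Delta(x+r(h)W)|^2$ for $h$ near $1$. The optimal $x+r(h)W$ is the closure of $P(h')$ for some $h'\in L$ near $1$, and $|P(h)\Delta P(h')|\ge c\|h-h'\|$. Hence $g(t)\ge ct^2$, and so $g''(0)\ge2c$. For small $t$ we obtain $g'(t)\ge ct$ and $g(t)\le Ct^2$, which proves \eqref{eqn:loj}.

Euler's identity for $\Phi$ and $\vol$ reads $n\Phi=\sum_ih_iA_i(\kappa_i-\lam)+N\vol\cdot(\lam-n/r)$. Therefore $|\nabla\Phi|\le C\max_i|\kappa_i-\lam|+C\Phi$. As $\Phi$ is small, \eqref{eqn:loj} gives $\Phi\le C\max_i|\kappa_i-\lam|^2$. Finally $\sum_\alpha r(h^\alpha)^N=\ell$ implies $\sum_\alpha r(h^\alpha)^n\le\ell$, so the left-hand side in the lemma is at most $\sum_\alpha\Phi(h^\alpha)$.
\end{proof}

\textbf{Proof of Proposition~\ref{prop:trap}.}

\medskip

Decrease $\e$ in Theorem~\ref{thm:facet} so that Lemma~\ref{lem:loj} applies for $\|h^\alpha-R\|\le\e$, and let $\e'\le\min\{\e,c_0/2\}$. Fix a large $T'$. Since $e_\infty\ge\ell\per_\phi(RW)$, for small $\tau$ the energy drops by at most $2\e'$ between the times $t_{k_0}$ and $T'+\vartheta$. By Lemma~\ref{lem:lam}(c), $|E_k|=m$ and $\En_k=\per_\phi(E_k)$ at all these steps.

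We apply Theorem~\ref{thm:facet} at $k_0$. We then apply it with $\gamma=0$ at time intervals of about $\vartheta/2$, as long as $\|a_k^\alpha-R\|\le\e$ for all $\alpha$. It follows that $E_k$ is a union of polytopes satisfying \eqref{eqn:dode} from time $t_{k_0}+C(\gamma+\tau)$ on, until either time $T'$ or the first exit from this neighborhood.

Along a subsequence the final times converge to some $T''\le T'$, the points $x_\alpha$ converge, and the multipliers converge weakly-$*$ to some $\lam$. The vectors $a_k^\alpha$ converge uniformly to Lipschitz functions $h^\alpha(t)$ on $[T,T'']$, where $T=t_*+C\gamma$. By \eqref{eqn:dode}, $\dot h_i^\alpha=\psi_i(\lam-\kappa_i(h^\alpha))$. Differentiating $\sum_\alpha\vol(h^\alpha)=m$ gives the formula for $\lam$ in \eqref{taylor}. The right-hand side of \eqref{taylor} is Lipschitz in $h$, so $h\in C^{1,1}$.

On $(T,T'')$ we have $\sum_\alpha S(h^\alpha(t))=e(t)$. Hence $Y:=\sum_\alpha S(h^\alpha)-\ell\per_\phi(RW)$ satisfies $0\le Y\le\e'$. By Lemmas~\ref{lem:poly}(c) and~\ref{lem:loj},
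$$
-\dot Y=\sum_{\alpha,i}\psi_iA_i(h^\alpha)\big(\lam-\kappa_i(h^\alpha)\big)^2\ge c\max\big\{Y,\ |\dot h|^2\big\}.
$$
Thus $Y$ decays exponentially and $\int_t^{T''}|\dot h|\le C\sqrt{Y(t)}$. In particular $\|h^\alpha-R\|\le C\sqrt{\e'}<\e/2$ on $[T,T'']$ if $\e'$ is small. So there is no exit, and $T''=T'$. As $T'$ is arbitrary, $h$ solves \eqref{taylor} on $[T,\infty)$ and converges exponentially. Its limit satisfies $\kappa_i(h^\alpha)=\lam$ for all $i,\alpha$. The proof of Lemma~\ref{lem:loj} then gives $\Phi(h^\alpha)=0$ and $r(h^\alpha)=n/\lam$, so each limit polytope is a translate of $RW$. The polytopes stay at distance at least $\eta/2$ from each other, and the translations $x_\alpha$ can be absorbed in $h^\alpha$.
\hfill$\Box$

\medskip

\textbf{Proof of Theorem~\ref{THM:2}.}

\medskip

By \eqref{eqn:einf}, Proposition~\ref{prop:trap} applies with $\ell=R=1$ and $k_0=0$. Since $\per_\phi(\Om_0)\le\per_\phi(W)+1$, its constants depend only on $\phi$ and $\psi$. If $\gamma=0$, then $T=0$, and uniqueness follows from uniqueness for \eqref{taylor}.
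\hfill$\Box$

\section{Approach to Wulff shapes}
\label{sec:approach}

In this section we fix a flat flow and find steps at which Proposition~\ref{prop:trap} can be applied. Constants may now depend on the flow. Let $\phi^\circ$ be the gauge of $W$, and let $D_k$ be the signed distance to $E_k$ defined with $\phi^\circ$ in place of $\psi^\circ$.

\begin{thm}
\label{thm:approach}
Let $R:=Nm/e_\infty$. Then $\ell:=m/|RW|$ is an integer, and $e_\infty=\ell\per_\phi(RW)$. For each large $T$ and each $\tau\le\tau(T)$ one can choose a \emph{good step} $k$, with $T<t_k\le2T$ and $|E_k|=m$, so that the following holds.

Let $T_j\to\infty$ and $\tau_j\le\tau(T_j)$, and let $E^j$ and $D^j$ be the sets and the signed distances at the good steps. Then $\per_\phi(E^j)\to e_\infty$. Along a subsequence there are points $x_j^1,\dots,x_j^\ell$ such that, with $G_j:=\bigcup_\alpha(x_j^\alpha+RW)$,
\begin{itemize}
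\item[(a)] $|E^j\Delta G_j|\to0$, and $D^j(x_j^\alpha+\cdot)\to\phi^\circ-R$ uniformly on $RW$;
\item[(b)] if the mutual distances of the sets $x_j^\alpha+RW$ stay bounded away from zero, then also $\sup_{E^j}\dist(\cdot,G_j)\to0$.
\end{itemize}
\end{thm}

We follow the Heintze--Karcher strategy of \cite{MR91,DM19,JN23,San26}. The compactness theorems in \cite{JN23,San26} need the curvature to be almost constant in $L^n$, whereas the flow controls it only in $L^2$. To get around this we use the evolution of the distance function away from the boundary, in the spirit of \cite{CMP17}, and we average it in time.

\subsection{Choice of the good steps}

\begin{lem}
\label{lem:diam}
$E_k\subset B_{C(1+\sqrt{t_k})}(0)$ for all $k$, where $C$ depends only on $\phi$, $\psi$ and $\Om_0$.
\end{lem}

\begin{proof}
Fix $i$, let $a_k:=\sup_{E_k}x\cdot p_i$, and let $\Gamma$ be as in Lemma~\ref{lem:out} with $E'=E_k$. Then $a_k-a_{k-1}\le\tau\psi_i\min_\Gamma v_k$. If $n(|W_i|_n/|\Gamma|_n)^{1/n}\ge C_0$, Lemmas~\ref{lem:out} and~\ref{lem:lam}(c) give $\min_\Gamma v_k\le C_0\|v_k\|_2$. Otherwise $|\Gamma|_n\ge c$, and $\min_\Gamma v_k\le|\Gamma|_n^{-1/2}\|v_k\|_2\le C\|v_k\|_2$. Since $\tau\sum_k\|v_k\|_2^2\le C$, we conclude by the Cauchy--Schwarz inequality.
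\end{proof}

Let $d_k:=|D_k|$. We define the rate at which the boundary recedes from a point by
$$
u_k:=(D_{k-1}-D_k)/\tau\ \hbox{ in }E_k,\qquad u_k:=(D_k-D_{k-1})/\tau\ \hbox{ in }\Rn\setminus\overline{E_k}.
$$
Its positive and negative parts are denoted by $u_k^\pm\ge0$. Fix $C_1\ge1$ with $C_1^{-1}\phi^\circ\le\psi^\circ\le C_1\phi^\circ$. The next lemma bounds the curvature of the level sets of $d_k$ from below. It is proved in Appendix~\ref{sec:app}.

\begin{lem}
\label{lem:dist}
Let $(U,\varsigma)$ be either $(E_k,1)$ or $(\Rn\setminus\overline{E_k},-1)$, and set $H:=\varsigma\lam_k-C_1u_k^++C_1^{-1}u_k^-$. Then $d_kH\le n$ in $U$. Moreover, there is a measurable $z:U\to\varsigma W$ with $z\cdot\nabla d_k=-1$ and $z\cdot\nabla u_k\le0$ a.e., such that
\begin{equation}
\label{eqn:dist}
\int_U(Kf+z\cdot\nabla f)\,dx\le\int_{\partial E_k}f\,\phi(\nu_{E_k})\,d\H^n
\end{equation}
for all Lipschitz $f\ge0$ on $\overline U$ with $f,\nabla f\in L^1(U)$. Here one can take $K=H$. If $U=E_k$ and $R'>\sup_Ud_k$, one can also take
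\begin{equation}
\label{eqn:K}
K=\frac n{R'-d_k}+\Big(\frac{R'}{R'-d_k}\Big)^2\Big(H-\frac n{R'}\Big).
\end{equation}
\end{lem}

\begin{prop}
\label{prop:good}
Let $M:=2C_0+1$. There is a function $\omega$, with $\omega(T)\to0$ as $T\to\infty$, such that for each large $T$ and all small $\tau$ there is $k$ with $T<t_k\le2T$ and
\begin{equation}
\label{eqn:good}
T\|v_k\|_2^2+\int_\Rn e^{-Md_k}u_k^+\,dx\le\omega(T).
\end{equation}
\end{prop}

\begin{proof}
Let $Y_k:=\int_\Rn e^{-Md_k}dx$ and $b:=C_1(|\lam_k|-M+1)_+$. By Lemma~\ref{lem:lam}(c), $b\le C\|v_k\|_2^2$. We use \eqref{eqn:dist} on both sides of $\partial E_k$, with $K=H$ and $f=e^{-Md_k}(u_k^--b)_+$. We have $H\ge1-M$ on $\{f>0\}$, and $z\cdot\nabla f\ge Mf$. On $\partial E_k$ we have $f\le C_1|v_k|$. Hence $\int f\le C\|v_k\|_2$, and so
\begin{equation}
\label{eqn:easy}
\int e^{-Md_k}u_k^-\,dx\le C\big(\|v_k\|_2+\|v_k\|_2^2Y_k\big).
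\end{equation}
Next, $d_k-d_{k-1}=\tau u_k-2d_{k-1}\chi_{E_k\Delta E_{k-1}}$ a.e., and $e^{-Md_{k-1}}\ge e^{-Md_k}(1+M(d_k-d_{k-1}))$. We integrate this and use \eqref{eqn:easy} and Lemma~\ref{lem:basic}(c) to obtain
\begin{equation}
\label{eqn:tele}
Y_k-Y_{k-1}+M\tau\int e^{-Md_k}u_k^+\,dx\le C_2\tau\big(\|v_k\|_2+\|v_k\|_2^2Y_k+\En_{k-1}-\En_k\big).
\end{equation}

By Lemma~\ref{lem:basic}(c) we can fix $T_0$ such that $C_2\tau\sum_{T_0<t_k\le2T}\|v_k\|_2^2\le\frac12$ for each $T>T_0$ and all $\tau$ small in terms of $T$. By Lemma~\ref{lem:diam}, $Y_{\lfloor T_0/\tau\rfloor}\le C$. Summing \eqref{eqn:tele}, we find that $Y^*:=\max_{T_0<t_k\le2T}Y_k$ satisfies $Y^*\le C\sqrt T+\frac12Y^*$. Summing once more gives
$$
\tau\sum_{T<t_k\le2T}\int e^{-Md_k}u_k^+\,dx\le C\sqrt T .
$$
So for small $\tau$ the average of the left-hand side of \eqref{eqn:good} over these steps is at most $\omega(T):=C(e(T)-e_\infty+T^{-1/2})$.
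\end{proof}

\subsection{Proof of Theorem~\ref{thm:approach}.}

We take the good steps from Proposition~\ref{prop:good} and mark all quantities at these steps by a superscript $j$. By Lemma~\ref{lem:lam} the multipliers $\lam^j$ are bounded, so $|E^j|=m$. If $\tau(T)$ is small enough, the monotonicity of $\En_k$ gives $\per_\phi(E^j)\to e_\infty=Nm/R$. By \eqref{eqn:lam}, Lemma~\ref{lem:diam} and \eqref{eqn:good}, we have $\lam^j\to n/R$. Since $d^j\le C$ in $E^j$, \eqref{eqn:good} also gives $\int_{E^j}(u^j)^+\to0$.

\medskip

\emph{Step 1: the volume of inner parallel sets.} Let $s>0$. On $\{D^j\le-R-s\}$, the bound $d^jH\le n$ implies $C_1(u^j)^+\ge\lam^j-n/(R+s)$, which has a positive limit. So the volume of this set tends to zero. As the functions $D^j$ are uniformly Lipschitz,
$$
\limsup_j\ \sup_{E^j}d^j\le R .
$$
Fix $R'>R$. For large $j$ the function in \eqref{eqn:K} satisfies
\begin{equation}
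\label{eqn:K2}
K\ge\frac n{R'-d^j}-C(R')(u^j)^+ .
\end{equation}
For $0<\sigma<R$ let $q(s):=\frac1N\big(R'-s-(R'-\sigma)^N(R'-s)^{-n}\big)_+$. Then $nq/(R'-s)-q'$ equals $1$ for $s<\sigma$ and $0$ for $\sigma<s<R'$. Hence \eqref{eqn:dist} with $f=q(d^j)$ yields $|\{-\sigma<D^j<0\}|\le q(0)\per_\phi(E^j)+o(1)$. Letting $j\to\infty$ and then $R'\to R$, we arrive at
\begin{equation}
\label{eqn:par}
\liminf_j|\{D^j\le-\sigma\}|\ge m(1-\sigma/R)^N .
\end{equation}
In particular there are sequences $(x_j)$ with $D^j(x_j)\to-R$. We call them \emph{centers}.

\medskip

\emph{Step 2: rigidity around a center.} Let $(x_j)$ be a center and let $D$ be a subsequential limit of $D^j(x_j+\cdot)$. By the analogue of \eqref{eqn:sd} for $\phi^\circ$, we have $D\le\phi^\circ-R$. For $r<R$ let $g:=(r-\phi^\circ)_+$. We use \eqref{eqn:dist} and \eqref{eqn:K2} with $f=(R'-d^j)g(\cdot-x_j)$, which vanishes on $\partial E^j$ for large $j$. Since $z\in W$, we have $z\cdot\nabla g\ge-\chi_{rW}$. Letting $j\to\infty$ and $R'\to R$ gives
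$$
\int_{rW}\phi^\circ\,dx=N\int g\,dx\le\int_{rW}(R+D)\,dx .
$$
Hence $D=\phi^\circ-R$ on $RW$. In particular, the interior of $RW$ is a connected component of $\{D<0\}$.

\medskip

\emph{Step 3: counting the centers.} Call two centers distinct if their difference tends to a nonzero vector or to infinity. By Step 2, the Wulff shapes of radius $R$ around distinct centers are disjoint and contained in $E^j$, up to sets of volume $o(1)$. So the number $\ell'$ of pairwise distinct centers satisfies $\ell'|RW|\le m$. Choose a subsequence and centers $x_j^1,\dots,x_j^{\ell'}$ with $\ell'$ maximal, and let $G_j$ be the union of their Wulff shapes. By maximality, $\liminf_j\inf_{\Rn\setminus G_j}D^j>-R$. For $\sigma$ close to $R$, Step 2 therefore gives
$$
|\{D^j\le-\sigma\}|\to\ell'|W|(R-\sigma)^N .
$$
Comparing with \eqref{eqn:par}, we find $\ell'|RW|=m$. Thus $\ell=\ell'$ is an integer and (a) holds. Also $e_\infty=Nm/R=\ell\per_\phi(RW)$.

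\medskip

\emph{Step 4: nothing remains outside.} Suppose that the shapes stay separated, but that there are $r>0$ and $y_j\in E^j$ with $\dist(y_j,G_j)\ge2r$ along a subsequence. We may take $r$ so small that the $r$-neighborhoods of the shapes are disjoint. By lower semicontinuity, these neighborhoods carry all of the limit perimeter $\ell\per_\phi(RW)$. Hence both the volume and the perimeter of $E^j$ in $B_r(y_j)$ tend to zero.

Let $\zeta$ be a cutoff function supported in $B_r(y_j)$, with $\zeta=1$ on $B_{r/2}(y_j)$ and $|\nabla\zeta|\le C/r$. For small $s>0$, we use \eqref{eqn:dist} in $U=\Rn\setminus\overline{E^j}$ with $K=H$ and $f=\zeta^{N+1}e^{-d^j/s}$. Since $d^j\le Cr$ in $B_r(y_j)$, the term containing $(u^j)^+$ tends to zero by \eqref{eqn:good}. Using H\"older's inequality we obtain
$$
\Big(\frac1s-\lam^j\Big)\int_Uf\le C\int_U\zeta^Ne^{-d^j/s}+o(1)\le C\Big(\int_Uf\Big)^{N/(N+1)}+o(1).
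$$
Thus $\limsup_j\int_Uf\le Cs^{N+1}$, with $C$ independent of $s$. On the other hand $d^j\le Cs$ in $B_s(y_j)\cap U$, so $\liminf_j\int_Uf\ge cs^N$. This is a contradiction for small $s$, and (b) follows.
\hfill$\Box$

\section{The proof of Theorem~\ref{THM:1}}
\label{sec:main}

We now combine Theorem~\ref{thm:approach} with Proposition~\ref{prop:trap}.

\medskip

\textbf{Proof of Theorem~\ref{THM:1}.}

\medskip

Let $\ell$ and $R$ be as in Theorem~\ref{thm:approach}. By \eqref{eqn:einf},
$$
\ell^{1/N}N|W|^{1/N}m^{n/N}=\ell\per_\phi(RW)=e_\infty\le\per_\phi(\Om_0).
$$
In particular \eqref{eqn:two} implies $\ell=1$.

Suppose that (b) fails. Then there is $\eta>0$ with the following property: if $t\ge1/\eta$ and $G$ is a union of $\ell$ translates of $RW$ with $|\Om_t\Delta G|\le\eta$, these translates have mutual distances at least $\eta$. Let $\e'$ be given by Proposition~\ref{prop:trap}.

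We claim that for some $T$ and all small $\tau$, the good step $k_0$ satisfies $\per_\phi(E_{k_0})\le e_\infty+\e'$ and \eqref{eqn:trap}, with $h^\alpha=R+\e'/2$, $\gamma=\e'$ and shapes at mutual distances at least $\eta$. Otherwise we can take $T_j\to\infty$ and $\tau_j\le\tau(T_j)$ for which this fails, with $\tau_j$ so small that $|E_{\lfloor t/\tau_j\rfloor}\Delta\Om_t|\le1/j$ for $t\le2T_j$. By Theorem~\ref{thm:approach}(a) and the choice of $\eta$, the sets $x_j^\alpha+RW$ have mutual distances at least $\eta$ for large $j$. Then parts (a) and (b) of that theorem give the two inclusions in \eqref{eqn:trap}. Since also $\per_\phi(E^j)\to e_\infty$, this is a contradiction.

Along a subsequence $t_{k_0}\to t_*\in[T,2T]$, and Proposition~\ref{prop:trap} yields (a).
\hfill$\Box$

\medskip

Let us recall the setting of \cite{KKP22}. One is given $\rho_0>0$ and a finite root system $\mathcal P\subset\mathbb S^{N-1}$, such that $\mathcal P\setminus\Pi$ spans $\Rn$ for each hyperplane $\Pi$ through the origin. The functions $\phi$ and $\psi$ are invariant under the reflections in $p^\perp$, $p\in\mathcal P$. With $\Psi_{p,s}$ denoting the reflection in $\{x\cdot p=s\}$, the reflection condition on a set $\Om$ is
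\begin{equation}
\label{eqn:refl}
\Psi_{p,s}(\Om\cap\{x\cdot p>s\})\subset\Om\quad\hbox{ for all }p\in\mathcal P\hbox{ and }s>\rho_0 .
\end{equation}
The volume condition is $m>|B_{\mathcal K\rho_0}|$, for an explicit constant $\mathcal K=\mathcal K(\mathcal P)$. We use it only through the following fact, from Theorem~2.7 and the proof of Theorem~4.2 in the arXiv version of \cite{KKP22}. There is an open ball $B$, containing the compact set $Z:=\{x:x\cdot p\le\rho_0\hbox{ for all }p\in\mathcal P\}$, such that every set of volume $m$ that satisfies \eqref{eqn:refl} contains $B$.

\medskip

\textbf{Proof of Corollary~\ref{cor:ref}.}

\medskip

At each step we choose, among the minimizers of \eqref{eqn:scheme}, one with the least value of $\int_E|x|^2dx$. We claim that all $E_k$ satisfy \eqref{eqn:refl}; a related construction appears in \cite{KK24}.

Suppose that $E_{k-1}$ does, and let $\Psi=\Psi_{p,s}$ with $x\cdot p>s>\rho_0$. Let $K$ be convex and symmetric about $p^\perp$. If $x+K\subset E_{k-1}$, then $\Psi x+K\subset E_{k-1}$. Indeed, the part of $\Psi x+K$ in $\{y\cdot p\ge s\}$ is contained in $x+K$, and the rest is covered by \eqref{eqn:refl}. Arguing in the same way for the complement, we get
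\begin{equation}
\label{eqn:mono}
\sd_{E_{k-1}}(\Psi x)\le\sd_{E_{k-1}}(x)\quad\hbox{ and }\quad D_{k-1}(\Psi x)\le D_{k-1}(x).
\end{equation}
Let $E^*$ be the polarization of $E_k$, equal to $E_k\cup\Psi E_k$ in $\{x\cdot p<s\}$ and to $E_k\cap\Psi E_k$ in $\{x\cdot p>s\}$. Polarization preserves volume, and it does not increase $\per_\phi$ since $\phi$ is symmetric. By \eqref{eqn:mono}, $E^*$ is also a minimizer. Unless $E^*=E_k$ a.e., it has a strictly smaller value of $\int|x|^2dx$. This proves the claim.

Consider a flat flow obtained from these sets, and the points $x_j^\alpha$ of Theorem~\ref{thm:approach}. Suppose that $x_j^\alpha\cdot p\ge\rho_0+c$ for some $c>0$ along a subsequence. Then \eqref{eqn:mono} gives $D^j(x_j^\alpha-sp)\le D^j(x_j^\alpha)$ for $0<s<2c$, which contradicts Theorem~\ref{thm:approach}(a). So we may assume that $x_j^\alpha\to x^\alpha\in Z$.

Since $|G_j|\to\ell|RW|$, the sets $x^\alpha+RW$ have disjoint interiors. If $\ell\ge2$, the segment from $x^1$ to $x^2$ therefore meets $x^1+\partial(RW)$, where $D^j\to0$. This is impossible, because the segment lies in $B\subset E^j$. Hence $\ell=1$, and Theorem~\ref{THM:1}(a) holds.
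\hfill$\Box$

\appendix

\section{Technical lemmas}
\label{sec:app}

\textbf{Proof of Lemma~\ref{lem:basic}.}

\medskip

(a) Let $G:=x+\sqrt\tau W$. By the divergence theorem, $\per_\phi(A)\ge N\tau^{-1/2}|A|$ for $A\subset G$, with equality for $A=G$. Submodularity then gives $\per_\phi(E_k\cup G)-\per_\phi(E_k)\le N\tau^{-1/2}|G\setminus E_k|$. By minimality,
$$
\int_{G\setminus E_k}\big(v_k+(N+1)\tau^{-1/2}\big)\,dx\ge0 .
$$
If $\sd_{E_{k-1}}(x)<-C\sqrt\tau$, the integrand is negative, and so $x\in E_k$. The other inclusion follows in the same way by removing $x-\sqrt\tau W$ from $E_k$.

(b) By (a), $|v_k|\le C\tau^{-1/2}$ within distance $\sqrt\tau$ of $\partial E_k$. Hence $\per_\phi(E_k)\le\per_\phi(F)+C\tau^{-1/2}|E_k\Delta F|$ whenever $E_k\Delta F\subset B_{\sqrt\tau}(x)$ and $x\in\partial E_k$. The claims follow by the usual comparison with $E_k\cup B_r(x)$ and $E_k\setminus B_r(x)$; see \cite[Theorem~21.11]{Mag12}. That argument only needs $\phi$ to be comparable to the Euclidean norm.

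(c) The second inequality follows by comparing $E_k$ with $E_{k-1}$. For the first, let $x\in\partial E_k$ with $v_k(x)\ne0$, and let $r:=c\tau|v_k(x)|$ with $c$ small. In $B_{5r}(x)$ the function $v_k$ has constant sign and $|v_k|$ is comparable to $r/\tau$. By (b),
$$
\tau\int_{\partial E_k\cap B_{5r}(x)}v_k^2\,d\H^n\le C\frac{r^{N+1}}\tau\le C\int_{(E_k\Delta E_{k-1})\cap B_r(x)}|v_k|\,dx .
$$
We conclude by Vitali's covering lemma.

(d) For $k\ge2$ and $s\le c\sqrt\tau$, (b) gives $|\{|\sd_{E_{k-1}}|\le s\}|\le Cs\En_0$. With (c) we get $|E_k\Delta E_{k-1}|\le Cs\En_0+\tau s^{-1}(\En_{k-1}-\En_k)$. Now sum over the steps between $j$ and $k$, with $s=c\tau|t_k-t_j|^{-1/2}$.
\hfill$\Box$

\medskip

\textbf{Proof of Lemma~\ref{lem:dist}.}

\medskip

We treat $U=E_k$ and write $d=d_k$. The same proof applies to the exterior, since the complement of $E_k$ satisfies \eqref{eqn:EL} with $\phi(-\,\cdot)$, $-\lam_k$ and $-v_k$ in place of $\phi$, $\lam_k$ and $v_k$. Throughout, $\tau$ and $k$ are fixed.

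\medskip

\emph{Step 1: smooth anisotropies.} Let $\phi^\e\to\phi$ be the support functions of smooth uniformly convex bodies. Let $U^\e$ minimize \eqref{eqn:scheme} with $\phi^\e$ in place of $\phi$ and $v_k+D_k$ in place of $v_k$. As in Lemma~\ref{lem:basic}, these sets are uniformly bounded and satisfy uniform density estimates. Because of the added term $D_k$, the set $E_k$ is the only minimizer of the limit problem. Hence $U^\e\to E_k$ in $L^1$ and the perimeters converge. By the density estimates, the signed distances converge locally uniformly. Lemma~\ref{lem:lam}(a) holds for $U^\e$ with the same proof. The corresponding multipliers $\lam^\e$ converge to $\lam_k$, since $D_k=0$ on $\partial E_k$.

Let $g$ be $C^2$ near $x_0\in\partial U^\e$, with $g(x_0)=0$, $\nabla g(x_0)\ne0$ and $g\ge0$ outside $U^\e$. Then
\begin{equation}
\label{eqn:visc}
\trace\big(D^2\phi^\e(\nabla g)D^2g\big)\ge\lam^\e-v_k-D_k\quad\hbox{ at }x_0 .
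\end{equation}
To see this, add $|x-x_0|^4$ to $g$, and let $F$ be the union of $U^\e$ with the part of $\{g<\sigma\}$ near $x_0$. The divergence theorem gives $\per_{\phi^\e}(F)-\per_{\phi^\e}(U^\e)\le\int_{F\setminus U^\e}\dv D\phi^\e(\nabla g)$. Now \eqref{eqn:visc} follows from \eqref{eqn:EL} as $\sigma\to0+$.

\medskip

\emph{Step 2: curvature of the level sets.} Let $\xi$ be the gauge dual to $\phi^\e$, and let $d^\e(y):=\min_{x\notin U^\e}\xi(x-y)$. This function is locally semiconcave in $U^\e$. Let $y$ be a point where it is twice differentiable, and let $x_0$ attain the minimum. Set
$$
p:=\nabla\xi(x_0-y)=-\nabla d^\e(y),\qquad\kappa^\e(y):=-\trace\big(D^2\phi^\e(p)D^2d^\e(y)\big).
$$
For any $\theta\in\R$, the function
$$
g(x):=\xi\big(x_0-y+(1-\theta)(x-x_0)\big)-d^\e\big(y+\theta(x-x_0)\big)
$$
is nonnegative outside $U^\e$, vanishes at $x_0$, and has gradient $p$ there. Hence \eqref{eqn:visc} applies to its Taylor polynomial plus any positive multiple of $|x-x_0|^2$. Since $D\phi^\e(\nabla\xi(x))=x/\xi(x)$ has divergence $n/\xi(x)$, we obtain
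$$
(1-\theta)^2\frac n{d^\e(y)}+\theta^2\kappa^\e(y)\ge\lam^\e-v_k(x_0)-D_k(x_0).
$$
As $\e\to0$, we have $D_k(x_0)=o(1)$ and $D_{k-1}(x_0)\le D_{k-1}(y)+\phi^\circ(x_0-y)=\tau u_k(y)+o(1)$, locally uniformly in $y\in U$. By the choice of $C_1$, $\tau v_k\le C_1D_{k-1}^+-C_1^{-1}D_{k-1}^-$. Therefore
\begin{equation}
\label{eqn:theta}
(1-\theta)^2\frac n{d^\e}+\theta^2\kappa^\e\ge H-o(1)\quad\hbox{ a.e., for all }\theta .
\end{equation}
The choice $\theta=0$ gives $dH\le n$ in the limit. The choices $\theta=1$ and $\theta=1-d^\e/R'$ give $\kappa^\e\ge K-o(1)$ for the two functions $K$ in the lemma.

\medskip

\emph{Step 3: the vector field.} Let $z^\e:=D\phi^\e(-\nabla d^\e)$, so that $z^\e\cdot\nabla d^\e=-1$. Then $\dv z^\e\ge\kappa^\e$ in distributions. Indeed, $z^\e=D\Theta(-\nabla d^\e)$ for the convex $C^{1,1}$ function $\Theta=(\phi^\e)^2/2$. If $d^\e$ is mollified in this formula, the divergence is locally bounded below by semiconcavity, and it converges a.e.\ to $\kappa^\e$. So Fatou's lemma applies.

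Let $z$ be a weak-$*$ limit of $z^\e$. Then $z\in W$ a.e.\ and $\dv z\ge K$ in $U$. The measures $\dv z^\e$ are locally uniformly bounded, and $d^\e\to d$ locally uniformly. Thus we can pass to the limit in $z^\e\cdot\nabla d^\e=\dv(d^\e z^\e)-d^\e\dv z^\e$ and get $z\cdot\nabla d=-1$. Since $\phi(\nabla D_{k-1})\le1$, we also have $\tau z\cdot\nabla u_k=z\cdot\nabla D_{k-1}-1\le0$.

\medskip

\emph{Step 4: the boundary term.} We use the following theorem of Schmidt \cite{Sch15}. A bounded open set $U$ whose perimeter equals $\H^n(\partial U)<\infty$ can be exhausted by smooth open sets $U_j\Subset U$ whose perimeters converge to that of $U$. By Lemma~\ref{lem:basic}(b) this applies to $E_k$. Testing $\dv z\ge K$ with $f$ times a mollification of $\chi_{U_j}$, and using $z\in W$, we find
$$
\int_{U_j}(Kf+z\cdot\nabla f)\,dx\le\int_{\partial U_j}f\,\phi(\nu)\,d\H^n .
$$
Now \eqref{eqn:dist} follows from Reshetnyak's continuity theorem. For the exterior we first take $f$ with bounded support and intersect $U$ with a large ball. The general case follows by a cutoff, since $H$ is bounded.
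\hfill$\Box$

\end{document}
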